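# Explicit model predictive control with ReLU networks of polynomial size

Claude

*Autonomous unpublished manuscript*

## Notation, conventions and definitions

We write $x_{(j)}$ for component $j$ of a vector, $\mathbb{Z}_i^j$ for the integers from $i$ to $j$, and $\|M\|_{\max}$ for the largest modulus of an entry of $M$. The expression $\operatorname{poly}(\cdot)$ stands for a quantity bounded by a fixed polynomial of its arguments. We set $\operatorname{clip}(a;l,u)\doteq\max\{\min\{a,u\},l\}$.

**Definition N.1** (ReLU network). A *network* is a finite list of instructions acting on real inputs and the constant $1$. Each instruction uses earlier values $a$, $a'$ to create one of

$$a+a',\qquad \gamma a,\qquad \max\{a,0\},$$

where $\gamma\in\mathbb{Q}$ is a stored constant. Some values are designated as outputs. The *size* is the number of instructions plus the number of bits of their constants. The network is *dyadic* if every constant is $\pm2^e$ with $e\in\mathbb{Z}$.

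Maxima, minima and clipping take a constant number of instructions. Up to polynomial factors, the size is the description length of an ordinary feedforward ReLU network. Instructions are evaluated exactly.

**Definition N.2** (Conformal order). For $h\in\mathbb{Z}_{>0}$, let $\mathcal{A}_h\doteq\{a\in\mathbb{Z}^n:\|a\|_\infty\le h\}$. We write $y\preceq\theta$ if, for every $a\in\mathcal{A}_h$, the number $a^\top y$ is zero or has the same sign as $a^\top\theta$.

This relation is transitive. If a cone is defined by inequalities $a^\top\theta\ge0$ with $a\in\mathcal{A}_h$, then it contains every $y\preceq\theta$ whenever it contains $\theta$.

## 1 Introduction

### 1.1 Motivation and objectives

An embedded model predictive control (MPC) law has to be evaluated in a fixed time and from a small memory. Krupa's thesis [1, §4.3] describes the two usual approaches. Explicit MPC is exact, but its table of regions can be exponentially large. First order solvers need little memory, but their number of iterations depends on the conditioning of the problem. Certifying that number is left as future work in [1, §5.9].

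The two approaches belong to one class of programs. With a fixed number of iterations, Algorithms 16, 17 and 19 of [1] only add, multiply by stored constants and clip, so they are networks. Every explicit law can also be written as a network. The underlying question is therefore how large a program without branches or divisions must be in order to compute the MPC law.

We answer this question up to polynomial factors. Let $\ell$ be the number of bits that describe the MPC problem.

1. A network of size $\operatorname{poly}(\ell,B)$ computes every component of the optimal solution and every constraint slack with **relative** error at most $2^{-B}$, at every feasible real state. The bound involves neither the number of regions nor a condition number, and no constraint qualification is needed.
2. This network identifies the optimal active set without error. One further linear solve gives the exact MPC law.
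3. If the feasible region has non-empty interior, the smallest network that computes the law exactly has size between $\log_2D$ and $\operatorname{poly}(\ell,\log D)$. Here $D$ is the common denominator of the affine pieces of the law.
4. The quantity $\log D$ can be exponential in the number of inputs. In that case no exact solver of this class fits in polynomial memory, however many iterations it performs.

The upper bounds follow from a general theorem. Any Boolean circuit that locates *integer* points in a piecewise linear map can be turned into a network that evaluates the map at all *real* points. The theorem also gives exact networks of polynomial size for linear optimization over any integer polytope with a polynomial time algorithm, including the matching polytope.

These are results on representation. The polynomials have high degree, and we do not propose the networks as practical solvers.

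### 1.2 Outline

Section 2 states the problem and reviews earlier work. Section 3 proves the general theorem. Section 4 applies it to MPC and to integer polytopes, and proves the lower bounds. Section 5 lists open questions.

## 2 Preliminaries

### 2.1 Problem formulation

We consider the parametric quadratic program (QP)

$$z^*(x)=\arg\min_z\Big\{\tfrac12z^\top Hz+\theta^\top C^\top z\;:\;Ez\le F\theta\Big\},\qquad\theta\doteq(x,1)\in\mathbb{R}^n,\tag{2.1}$$

where $x$ collects the current state and, if desired, the reference.

**Assumption 2.1.** The matrices $H$, $C$, $E$ and $F$ are rational, and $H$ is symmetric positive definite.

We denote by $\ell$ the bit length of these matrices, by $\mathcal{F}$ the set of $x$ for which (2.1) is feasible, and by $s^*(x)\doteq F\theta-Ez^*(x)$ the optimal slacks. The control law $\kappa(x)$ is a fixed subvector of $z^*(x)$.

The formulations (5.16), (5.17) and (5.42) of [1], with positive definite weights, take this form once the predicted states are eliminated and equalities are written as pairs of inequalities. Then $\ell$ is polynomial in the horizon and in the bit length of the model, weights and bounds.

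### 2.2 A brief state of the art

The law $\kappa$ is continuous and piecewise affine [2], and is thus computed by some network [3]. The general exact constructions known to us, such as [4], have size bounds that grow with the number of regions. The same is true of the storage needed by search trees [5].

Iteration bounds for first order methods [6, 7] control an absolute error. They depend on condition numbers or on bounds for the multipliers, which can be exponential in $\ell$. Networks obtained by unrolling a solver [8] inherit the convergence behaviour of that solver. Convex QPs can be solved exactly in polynomial time [9], but by algorithms that branch and divide.

The same representation question has been studied in combinatorial optimization. Hertrich and Sering [10] gave exact networks of polynomial size for minimum spanning trees and maximum flows. Hertrich and Loho [11] proposed virtual extension complexity as a route to lower bounds. To our knowledge, no polynomial bound was available for weighted matching, nor for exact active set identification in general MPC.

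Our proof uses several known ideas.

- Algorithm 1 is the decomposition of Frank and Tardos [12], applied to a rounded input.
- Fournier and Koiran [13] transferred Boolean computations to additive machines over the reals. Their machines can branch, which a network cannot.
- Digit extraction by ReLU units appears in [14], and the use of medians to repair its failures in [15].
- The removal of randomness follows Adleman's argument, in the form used for real inputs in [16].
- Denominators of weights were used for depth lower bounds in [17].

The step we add is to run the Boolean computation at a sequence of input-dependent scales, in such a way that the pieces add up without a division.

### 2.3 Algorithmic tools

We use the following facts.

**(T1)** [18, Proposition 1.39]. Given $\alpha\in\mathbb{Q}^n$ and a rational $\varepsilon\in(0,1)$, a polynomial time algorithm finds $v\in\mathbb{Z}^n$ and an integer $q$ with $1\le q\le2^{n^2}\varepsilon^{-n}$ and $\|q\alpha-v\|_\infty\le\varepsilon$.

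**(T2)** Given integer vectors $v_1,\dots,v_i$, a polynomial time algorithm finds an *integer* matrix $P$ with $P^2=P$ and $\ker P=\operatorname{span}(v_1,\dots,v_i)$. Indeed, let $V$ be the matrix of these columns and $\rho$ its rank. The Hermite normal form [19, §5.3] provides a unimodular $U$ such that the last $n-\rho$ rows of $UV$ vanish, and we take $P=U^{-1}\operatorname{diag}(\mathbf{0}_{\rho\times\rho},\mathbf{I}_{n-\rho})U$.

**(T3)** Rational convex QPs can be solved exactly in polynomial time [9], and so can the problem of finding a basic feasible solution of a linear program [19].

**(T4)** A polynomial time algorithm, restricted to inputs of a given length, is computed by a Boolean circuit of polynomial size that can be built in polynomial time.

## 3 ReLU networks for piecewise linear maps

This section considers a map $f:\mathcal{K}\to\mathbb{R}^m$, with $\mathcal{K}\subseteq\mathbb{R}^n$, and an integer $h\ge1$. Let $c$ be the least power of two larger than $nh$, and $2^\nu$ the least power of two not smaller than $8n^2$. We also use the powers of two

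$$\bar q\doteq2^{n^2}(2c)^n,\qquad\Pi\doteq(2c\bar q)^n,\qquad2^b\doteq8c\bar q.$$

Their logarithms are $\operatorname{poly}(n,\log h)$.

**Assumption 3.1.** We assume that:

*(i)* $\mathcal{K}$ is a finite union of cones, called *regions*, each defined by inequalities $a^\top\theta\ge0$ with $a\in\mathcal{A}_h$.

*(ii)* On each region $R$ we have $f(\theta)=G_R\theta$, where the rows of $d_RG_R$ belong to $\mathcal{A}_h$ for some $d_R\in\mathbb{Z}_1^h$.

*(iii)* A Boolean circuit with $S$ gates, called the *locator*, takes any $p\in\mathcal{K}\cap\mathbb{Z}^n$ with $\|p\|_\infty\le\Pi$ and returns $(d_R,d_RG_R)$ for a region $R$ containing $p$.

A network is continuous, so it cannot hold a bit that flips when $\theta$ crosses a facet. Moreover, $\theta$ may be arbitrarily close to several facets, at unrelated distances, so no fixed number of digits reveals its region. We therefore split $\theta$ into at most $n$ parts of decreasing magnitude. The bits that describe each part are multiplied by the magnitude of that part, and vanish with it.

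### 3.1 Decomposition of a real vector

Algorithm 1 performs the splitting. Floors are taken componentwise. The shifts $\tau_i$ play no role until Section 3.3.

---

**Algorithm 1:** Decomposition into conformal integer vectors

**Require:** $\theta\in\mathbb{R}^n$, $\tau=(\tau_1,\dots,\tau_n)$ with $\tau_i\in\mathbb{Z}_0^{2^\nu-1}$

1. $r_1\leftarrow\theta$, $\;p_0\leftarrow\mathbf{0}$, $\;Q_0\leftarrow1$, $\;i\leftarrow1$
2. **while** $r_i\ne\mathbf{0}$ **do**
3. $\quad\sigma_i\leftarrow\|r_i\|_\infty$
4. $\quad t_i\leftarrow\frac14(\mathbf{1}+r_i/\sigma_i)+2^{-b-\nu}\tau_i\mathbf{1}$
5. $\quad\alpha_i\leftarrow2^{2-b}\lfloor2^bt_i\rfloor-\mathbf{1}$
6. $\quad(q_i,v_i)\leftarrow$ output of (T1) for $\alpha_i$ and $\varepsilon=1/(2c)$
7. $\quad r_{i+1}\leftarrow q_ir_i-\sigma_iv_i$
8. $\quad p_i\leftarrow v_i+cq_ip_{i-1}$, $\;Q_i\leftarrow q_iQ_{i-1}$, $\;i\leftarrow i+1$
9. **end while**

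---

Let $k$ be the number of iterations, and set $\sigma_i=0$ for $i>k$. We define

$$\mu_i\doteq\sigma_i-c\,\sigma_{i+1},\qquad\mathcal{E}_i\doteq\operatorname{span}(v_1,\dots,v_i)=\operatorname{span}(p_1,\dots,p_i),\qquad\mathcal{E}_0\doteq\{\mathbf{0}\}.$$

The next proposition gathers the properties of the algorithm. Claim *(i)* bounds its quantities, claim *(ii)* places the vectors $p_i$ in every region that contains $\theta$, and claim *(iii)* recovers $\theta$ from them.

**Proposition 3.2.** For every $\theta\ne\mathbf{0}$, every $\tau$ and every $i\in\mathbb{Z}_1^k$:

*(i)* $k\le n$, $\;\sigma_{i+1}\le\sigma_i/c$, $\;\|v_i\|_\infty\le q_i\le\bar q$ and $\|p_i\|_\infty\le\Pi$.

*(ii)* $p_1\preceq p_2\preceq\dots\preceq p_k\preceq\theta\preceq p_k$.

*(iii)* $\theta-r_i/Q_{i-1}\in\mathcal{E}_{i-1}$, and $\theta=\sum_{j=1}^k\mu_jp_j/Q_j$ with $0\le\mu_j\le\sigma_j$.

***Proof:*** Steps 4 and 5 add a number in $[0,2^{2-b})$ to each component of $r_i/\sigma_i$, and then subtract a number in the same range. Hence $\|\alpha_i-r_i/\sigma_i\|_\infty\le2^{2-b}=1/(2c\bar q)$. By (T1), $q_i\le\bar q$ and

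$$\|r_{i+1}\|_\infty/\sigma_i=\|q_ir_i/\sigma_i-v_i\|_\infty\le1/c<1.\tag{3.1}$$

Since $v_i$ is an integer vector, this gives $\|v_i\|_\infty\le q_i$. If a component of $r_i/\sigma_i$ equals $0$ or $\pm1$, the same component of $r_{i+1}/\sigma_i$ is an integer of modulus less than one, and thus zero. The support of $r_i$ therefore shrinks strictly, and $k\le n$. Finally, $\|p_i\|_\infty\le\bar q(1+c\|p_{i-1}\|_\infty)$ gives $\|p_i\|_\infty\le(2c\bar q)^i$. This proves claim *(i)*.

Step 7 yields, by induction,

$$\theta=\frac{r_{i+1}}{Q_i}+\sum_{j=1}^i\frac{\sigma_jv_j}{Q_j},\qquad i\in\mathbb{Z}_0^k.\tag{3.2}$$

This gives the first part of claim *(iii)*. For the second, take $i=k$ and substitute $v_j/Q_j=p_j/Q_j-c\,p_{j-1}/Q_{j-1}$. The bounds on $\mu_j$ follow from (3.1).

To prove claim *(ii)*, fix $a\in\mathcal{A}_h$. If all the $a^\top v_j$ vanish, so do $a^\top\theta$ and all the $a^\top p_i$. Otherwise let $j$ be the first index with $a^\top v_j\ne0$. Then $a^\top p_i=0$ for $i<j$, and $a^\top p_j=a^\top v_j$. Since $|a^\top v_i|\le nhq_i<cq_i$, step 8 shows that $a^\top p_i$ is a non-zero integer with the sign of $a^\top v_j$ for every $i\ge j$. By (3.2),

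$$Q_j\,a^\top\theta=\sigma_j\,a^\top v_j+a^\top r_{j+1},\qquad|a^\top r_{j+1}|\le nh\,\sigma_j/c<\sigma_j.$$

Thus $a^\top\theta$ has that sign as well. ■

We now derive two expansions of $f(\theta)$. The first has no cancellation, so its coefficients can be rounded. The second has no division by $Q_i$, so it can be evaluated exactly.

Let $G_i$ be the matrix that the locator returns for $p_i$, with $G_0\doteq\mathbf{0}$. Let $P_i$ be the matrix given by (T2) for $v_1,\dots,v_i$, with $P_0\doteq\mathbf{I}$. By (T2) there is a power of two $\omega$, with $\log\omega=\operatorname{poly}(n,\log h)$, such that $n\|P_i\|_{\max}\le\omega$ in every run.

**Proposition 3.3.** Let Assumption 3.1 hold and $\theta\in\mathcal{K}\setminus\{\mathbf{0}\}$. Then every $p_i$ belongs to $\mathcal{K}$. Moreover, with $\phi_i\doteq G_ip_i/Q_i$ and $y_i\doteq P_{i-1}\theta$:

*(i)* $f(\theta)=\sum_{i=1}^k\mu_i\phi_i$. Each component of $\phi_i$ either vanishes, or has modulus at least $1/\Pi$ and the sign of the same component of $f(\theta)$.

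*(ii)* $f(\theta)=\sum_{i=1}^k(G_i-G_{i-1})y_i$, where $y_1=\theta$, $\;y_{i+1}=P_iy_i$ and $\|y_i\|_\infty\le\omega\sigma_i$.

***Proof:*** Let $R$ be a region containing $\theta$. Since $p_i\preceq\theta$, we have $p_i\in R$, and so $G_ip_i=f(p_i)=G_Rp_i$. Applying $G_R$ to Proposition 3.2.*(iii)* gives the first expansion. The rows of $d_RG_R$ belong to $\mathcal{A}_h$, which gives the statement on signs. A non-zero component of $\phi_i$ has modulus at least $1/(d_RQ_i)\ge1/(h\bar q^n)\ge1/\Pi$. This proves claim *(i)*.

The region returned for $p_i$ contains $p_1,\dots,p_i$, by Proposition 3.2.*(ii)*. Hence $G_ip_j=f(p_j)=G_{i-1}p_j$ for $j<i$, so $G_i-G_{i-1}$ vanishes on $\mathcal{E}_{i-1}$. Since $\theta-y_i\in\ker P_{i-1}=\mathcal{E}_{i-1}$, the sum in claim *(ii)* equals

$$\sum_{i=1}^k(G_i-G_{i-1})\theta=G_k\theta.$$

This is $f(\theta)$, because $\theta\preceq p_k$. The inclusion $\theta-y_i\in\mathcal{E}_{i-1}\subseteq\ker P_i$ gives $y_{i+1}=P_iy_i$. Finally, Proposition 3.2.*(iii)* gives $y_i=P_{i-1}r_i/Q_{i-1}$, from which the bound follows. ■

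### 3.2 Boolean computations at a variable scale

**Definition 3.4** (Level). Let $\sigma\ge0$ be a value computed by a network. A bit $\beta\in\{0,1\}$ is *held at level* $\sigma$ if the network has computed $\beta\sigma$. An integer is held at level $\sigma$ if the binary digits of its positive and negative parts are.

**Lemma 3.5.** Each of the following operations is performed by a fixed dyadic network, whose size is polynomial in the number of gates and digits involved and in $\log\omega$, $b$ and $\nu$.

*(i)* Given the inputs of a Boolean circuit at level $\sigma$, produce its outputs at level $\sigma$.

*(ii)* Given a bit at level $\sigma$ and a value $\sigma'\in[0,\sigma]$, produce the bit at level $\sigma'$.

*(iii)* Given an integer $w$ at level $\sigma$ and a value $y$ with $|y|\le\omega\sigma$, produce $wy$.

*(iv)* Given $\sigma$ and $t\sigma$, where $t\in[0,1)$ and $2^bt$ is at distance at least $2^{-\nu}$ from $\mathbb{Z}$, produce $\lfloor2^bt\rfloor$ at level $\sigma$.

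If the level of the output in *(i)*, *(ii)* or *(iv)*, or the level of $w$ in *(iii)*, is zero, then the output is zero.

***Proof:*** Negation is $\sigma-\beta\sigma$ and conjunction is $\min\{\beta\sigma,\beta'\sigma\}$, which proves *(i)*. For *(ii)*, use $\min\{\beta\sigma,\sigma'\}$. For *(iii)*, each digit $\beta$ of $w$ gives

$$\beta y=\operatorname{clip}(y;-\omega\beta\sigma,\,\omega\beta\sigma),$$

and these products are added with the corresponding signed powers of two.

For *(iv)*, start from $\xi_0=t\sigma$ and compute, for $l\in\mathbb{Z}_1^b$,

$$\eta_l=\operatorname{clip}\big(2^{b+\nu}(2\xi_{l-1}-\sigma);\,0,\sigma\big),\qquad\xi_l=2\xi_{l-1}-\eta_l.$$

Suppose that $\sigma>0$ and that $\xi_{l-1}/\sigma$ is the fractional part of $2^{l-1}t$. Then $2\xi_{l-1}/\sigma-1$ differs from $2^lt$ by an integer, so its modulus is at least $2^{-b-\nu}$. Thus $\eta_l$ is $\sigma$ times the $l$-th binary digit of $t$, and $\xi_l/\sigma$ is the fractional part of $2^lt$. The claim follows by induction. The last statement is immediate from the formulas. ■

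### 3.3 Construction of the network

Lemma 3.5.*(iv)* requires a margin. We call $\tau$ *clean for* $\theta$ if, in every iteration of Algorithm 1, every component of $2^bt_i$ is at distance at least $2^{-\nu}$ from $\mathbb{Z}$. A short list of shifts contains a clean majority for all real inputs at once.

**Proposition 3.14** is not needed for the decomposition itself; the required statement is the following one.

**Proposition 3.6.** For every $B\in\mathbb{Z}_{>0}$ there is an odd integer $J=\operatorname{poly}(n,\log h,B)$ with the following property. If $\tau^1,\dots,\tau^J$ are drawn independently and uniformly, then with probability at least $1-2^{-B}$, every $\theta\in\mathbb{R}^n$ has more than $J/2$ clean vectors among them.

***Proof:*** First fix $\theta$. The vector $r_i$ depends only on $\tau_1,\dots,\tau_{i-1}$. As $\tau_i$ varies, a component of $2^bt_i$ takes $2^\nu$ equally spaced values modulo one. At most two of them are at distance less than $2^{-\nu}$ from $\mathbb{Z}$. A uniform $\tau$ therefore fails to be clean with probability at most $2n^22^{-\nu}\le1/4$. By Hoeffding's inequality, at least half of the $J$ vectors fail with probability at most $e^{-J/8}$.

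Next we show that only finitely many $\theta$ need to be considered. Let $h'\doteq2^{b+\nu+1}(2\bar q)^n$, and let $\theta$ and $\theta'$ give the same sign to every linear form in $\mathcal{A}_{h'}$. Run Algorithm 1 on both with the same $\tau$.

Suppose that $r_i=U_i\theta$ and $r_i'=U_i\theta'$ for a common integer matrix with $\|U_i\|_{\max}\le(2\bar q)^{i-1}$, as is the case for $i=1$. The signs of $r_{i(j)}$ and of $r_{i(j)}\pm r_{i(j')}$ agree in the two runs. So either both runs stop, or $\sigma_i=u^\top\theta$ and $\sigma_i'=u^\top\theta'$, where $u^\top$ is plus or minus a row of $U_i$. For each $l\in\mathbb{Z}_0^{2^{b+\nu}}$, the quantity

$$\big(2^{b+\nu}t_{i(j)}-l\big)\sigma_i=2^{b+\nu-2}\big(\sigma_i+r_{i(j)}\big)+(\tau_i-l)\sigma_i$$

is given in both runs by the same form in $\mathcal{A}_{h'}$. The signs of these forms determine $\alpha_i$ and whether the margin holds. Both runs thus produce the same $(q_i,v_i)$, and the induction continues with $U_{i+1}=q_iU_i-v_iu^\top$. Hence $\theta$ and $\theta'$ have the same clean vectors.

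Finally, $M$ linear forms on $\mathbb{R}^n$ have at most $(2M+1)^n$ sign patterns. This follows by induction, since a new form adds at most twice the number of patterns on its kernel. With $M=(2h'+1)^n$, the number $T$ of patterns satisfies $\ln T=\operatorname{poly}(n,\log h)$. Take $J\ge8(\ln T+B)$ and apply the union bound. ■

We can now state the general theorem. Claim *(i)* holds for every map under Assumption 3.1. Claim *(ii)* gives exactness at a cost that depends on the denominators.

**Theorem 3.7.** Let Assumption 3.1 hold.

*(i)* For every $B\in\mathbb{Z}_{>0}$ there is a dyadic network $\hat f$ of size $\operatorname{poly}(n,m,\log h,S,B)$ such that, for all $\theta\in\mathcal{K}$ and $j\in\mathbb{Z}_1^m$,

$$\hat f_{(j)}(\theta)=(1-\delta)f_{(j)}(\theta)\quad\text{for some }\delta\in[0,2^{-B}].\tag{3.3}$$

Given the locator, a randomized polynomial time algorithm constructs such a network with probability at least $1-2^{-B}$.

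*(ii)* Let $D\in\mathbb{Z}_{>0}$ be such that $DG_R$ is an integer matrix for every region returned by the locator. Then a network of size $\operatorname{poly}(n,m,\log h,S,\log D)$ computes $f$ exactly on $\mathcal{K}$.

***Proof:*** We first fix $\tau$ and build a network that is correct at every $\theta\in\mathcal{K}$ for which $\tau$ is clean. It has $n$ stages. Stage $i$ receives $r_i$, together with $\alpha_1,\dots,\alpha_{i-1}$ at level $\sigma_{i-1}$, and does the following.

1. It computes $\sigma_i=\|r_i\|_\infty$ and lowers the digits of $\alpha_1,\dots,\alpha_{i-1}$ to level $\sigma_i\le\sigma_{i-1}$, by Lemma 3.5.*(ii)*.
2. It computes $\sigma_it_i=\frac14(\sigma_i\mathbf{1}+r_i)+2^{-b-\nu}\tau_i\sigma_i\mathbf{1}$, expanding the fixed integer $\tau_i$ in binary. The components of $t_i$ lie in $[0,1)$, so Lemma 3.5.*(iv)* gives the digits of $\alpha_i$ at level $\sigma_i$.
3. It runs at level $\sigma_i$ a Boolean circuit that computes $q_i$, $v_i$, $p_i$, $Q_i$, $P_i$, $G_i$ and $G_{i-1}$ from $\alpha_1,\dots,\alpha_i$. This circuit has polynomial size by (T1), (T2), (T4) and Assumption 3.1.*(iii)*.
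4. It computes $r_{i+1}=q_ir_i-\sigma_iv_i$ by Lemma 3.5.*(iii)*, whose operands here have modulus at most $\sigma_i$.

For claim *(i)*, the circuit also truncates each component of $\phi_i$ towards zero to a multiple of $2^{-B}/\Pi$. Call the result $\hat\phi_i$. The stage computes $\mu_i=\sigma_i-c\|r_{i+1}\|_\infty\in[0,\sigma_i]$ and, by Lemma 3.5.*(iii)* and a dyadic scaling, the vector $\mu_i\hat\phi_i$. The output is the sum of these vectors. By Proposition 3.3.*(i)*, each truncation has relative error at most $2^{-B}$, and the terms of each component do not have opposite signs. Thus the output satisfies (3.3).

For claim *(ii)*, stage $i$ also receives $y_i$, and its circuit computes the integer matrix $D(G_i-G_{i-1})$. Since $\|y_i\|_\infty\le\omega\sigma_i$, Lemma 3.5.*(iii)* produces $D(G_i-G_{i-1})y_i$ and $y_{i+1}=P_iy_i$. The output is the sum of the former vectors multiplied by the constant $1/D$. It equals $f(\theta)$ by Proposition 3.3.*(ii)*.

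In both cases the stages $i>k$ work at level zero and contribute nothing. This also covers $\theta=\mathbf{0}$.

Now take $\tau^1,\dots,\tau^J$ as in Proposition 3.6, with $B=1$ in the case of claim *(ii)*. Run the $J$ networks in parallel and return the componentwise median, which takes $O(mJ^2)$ maxima and minima. For each $\theta\in\mathcal{K}$ and each component, more than half of the values lie in the interval prescribed by (3.3), or equal $f_{(j)}(\theta)$ in case *(ii)*. The median then has the same property. Drawing the shifts is the only random step of the construction. ■

## 4 Application to MPC

### 4.1 Networks for the MPC law

**Definition 4.1** (Denominator of the law). Suppose that $\mathcal{F}$ has non-empty interior. The *denominator* $D$ of $\kappa$ is the least positive integer such that $DK$ and $DK_0$ have integer entries for every affine map $Kx+K_0$ that coincides with $\kappa$ on a non-empty open set.

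The next lemma gives the lower bounds. Its second claim does not involve the number of instructions.

**Lemma 4.2.** Suppose that $\mathcal{F}$ has non-empty interior and that a network computes $\kappa$ exactly on $\mathcal{F}$. Then:

*(i)* Its size is at least $\log_2D$.

*(ii)* Every prime factor of $D$ divides the denominator of one of its constants.

***Proof:*** Take a non-empty open set on which $\kappa$ is affine. Going through the instructions in order, shrink it to a non-empty open set on which each $\max\{a,0\}$ is identically $a$ or identically $0$. All values are then affine functions of $x$.

Let $\Delta_j$ be the product of the denominators of the constants in the first $j$ instructions. By induction, the coefficients of all values computed so far belong to $\Delta_j^{-1}\mathbb{Z}$. The final product $\Delta$ does not depend on the open set, so $D$ divides $\Delta$. Both claims follow. ■

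The following theorem is our main result.

**Theorem 4.3.** Consider problem (2.1) under Assumption 2.1.

*(i)* For every $B\in\mathbb{Z}_{>0}$ there is a dyadic network of size $\operatorname{poly}(\ell,B)$ that, at every $x\in\mathcal{F}$, returns each component of $(z^*(x),s^*(x))$ multiplied by a factor in $[1-2^{-B},1]$. A randomized algorithm constructs it in time $\operatorname{poly}(\ell,B)$ with probability at least $1-2^{-B}$.

*(ii)* The set $\mathcal{J}$ of slack outputs that equal zero is the optimal active set. The linear system

$$Hz+E_{\mathcal{J}}^\top\lambda=-C\theta,\qquad E_{\mathcal{J}}z=F_{\mathcal{J}}\theta\tag{4.1}$$

is solvable, and all its solutions have $z=z^*(x)$.

*(iii)* If $\mathcal{F}$ has non-empty interior, the least size $\mathsf{s}$ of a network that computes $\kappa$ exactly on $\mathcal{F}$ satisfies

$$\log_2D\;\le\;\mathsf{s}\;\le\;\operatorname{poly}(\ell,\log D).$$

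***Proof:*** Regard $\theta$ as a free parameter of (2.1), and let $\mathcal{K}$ be the convex cone of those $\theta$ with $\theta_{(n)}\ge0$ for which the QP is feasible. For each index set $I$ such that the rows of $E_I$ are linearly independent, system (4.1) with $I$ in place of $\mathcal{J}$ has a unique solution $(z_I(\theta),\lambda_I(\theta))$, which is linear in $\theta$. Define

$$R_I\doteq\{\theta:\theta_{(n)}\ge0,\;Ez_I(\theta)\le F\theta,\;\lambda_I(\theta)\ge0\}.$$

On $R_I$ the optimality conditions hold, so $z^*=z_I$. Conversely, the constraints are linear, so multipliers exist at every $\theta\in\mathcal{K}$. A basic choice of multipliers is supported on linearly independent active rows. The cones $R_I$ therefore cover $\mathcal{K}$.

By Cramer's rule, Assumption 3.1.*(i)* and *(ii)* hold for $f=(z^*,s^*)$, and for its subvector $\kappa$, with $\log h=\operatorname{poly}(\ell)$. To locate an integer point, solve the QP, find basic multipliers, and take their support as $I$. By (T3) and (T4) this gives a locator with $S=\operatorname{poly}(\ell)$. Claim *(i)* follows from Theorem 3.7.*(i)* with input $\theta=(x,1)$.

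The factors in claim *(i)* are positive, so $\mathcal{J}$ is exactly the active set. The optimal solution and its multipliers solve (4.1). Any solution of (4.1) minimizes the strictly convex cost subject to $E_{\mathcal{J}}z=F_{\mathcal{J}}\theta$, so its part $z$ is unique. This proves claim *(ii)*.

The lower bound in claim *(iii)* is Lemma 4.2.*(i)*. For the upper bound, we modify the locator so that it returns only regions with non-empty interior. Since $\mathcal{K}$ has non-empty interior, it contains a point at which no non-zero form of $\mathcal{A}_h$ vanishes. Proposition 3.2 applied to that point gives an integer vector $w=p_k\in\mathcal{K}$ with the same property and $\|w\|_\infty\le\Pi$. We store $w$ in the circuit.

Given $p\in\mathcal{K}\cap\mathbb{Z}^n$, apply the algorithm above to $p'=c\,\Pi\,p+w\in\mathcal{K}$. For $a\in\mathcal{A}_h\setminus\{\mathbf{0}\}$ we have $0<|a^\top w|<c\,\Pi$. Hence $a^\top p'\ne0$, and $a^\top p'$ has the sign of $a^\top p$ whenever the latter is non-zero. The region returned thus contains $p$ and a neighbourhood of $p'$.

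The section of this region at $\theta_{(n)}=1$ has non-empty interior, so its matrix is one of the matrices $[K\;\;K_0]$ of Definition 4.1. Theorem 3.7.*(ii)* applies with the denominator $D$. ■

**Remark 4.4.** *The network followed by (4.1) reproduces the MPC law on all of $\mathcal{F}$, including its boundary and its degenerate states. The recursive feasibility and stability properties of the formulation therefore carry over unchanged. Without (4.1), input bounds that contain the origin are still satisfied exactly, because the error is always towards zero.*

### 4.2 The cost of exactness

The linear solve cannot be removed at polynomial cost, even for horizon one and input bounds alone.

**Theorem 4.5.** For every $m\ge2$ there is an MPC problem with a controllable model, $m$ inputs, $m+1$ states and $\ell=\operatorname{poly}(m)$ that has the following property. In any network that computes its law exactly, the distinct constants occupy $\Omega(2^m)$ bits.

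***Proof:*** Index the state by $\mathbb{Z}_0^m$ and consider

$$x^+_{(0)}=x_{(0)}+\sum_{i=1}^mu_{(i)},\qquad x^+_{(i)}=u_{(i)}-x_{(i)},\quad i\in\mathbb{Z}_1^m.$$

The eigenvalues are $1$ and $-1$, and the Hautus test shows that the model is controllable. The controller minimizes

$$\big(x^+_{(0)}\big)^2+\sum_{i=1}^m2^{-i}\Big(\big(x^+_{(i)}\big)^2+u_{(i)}^2\Big)\qquad\text{subject to }\|u\|_\infty\le1.$$

Half the derivative of this cost with respect to $u_{(i)}$ is $x^+_{(0)}+2^{-i}(2u_{(i)}-x_{(i)})$.

Fix a non-empty set $I\subseteq\mathbb{Z}_1^m$. Consider the state with $x_{(0)}=|I|-m$, with $x_{(i)}=0$ for $i\in I$, and with $x_{(i)}=3$ otherwise. The input with $u_{(i)}=0$ for $i\in I$ and $u_{(i)}=1$ otherwise gives $x^+_{(0)}=0$. It is optimal, and its active bounds have strictly positive multipliers. The same bounds are therefore active on a neighbourhood, where

$$u_{(i)}=\tfrac12x_{(i)}-2^{i-1}x^+_{(0)}\quad(i\in I),\qquad x^+_{(0)}=\frac{x_{(0)}+\frac12\sum_{i\in I}x_{(i)}+m-|I|}{q_I},$$

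with $q_I\doteq1+\sum_{i\in I}2^{i-1}$. The gain from $x_{(0)}$ to $u_{(i)}$, for $i\in I$, is thus $-2^{i-1}/q_I$.

As $I$ varies, $q_I$ takes every value in $\mathbb{Z}_2^{2^m}$. Every odd prime below $2^m$ therefore divides $D$. By Lemma 4.2.*(ii)*, the product of these primes divides the product of the denominators of the distinct constants. By Chebyshev's estimate, its logarithm is $\Omega(2^m)$. ■

In particular, a solver that repeats additions, multiplications by stored rational constants and projections onto boxes cannot be made exact by running a larger fixed number of iterations, unless it stores exponentially many bits.

### 4.3 Application to integer polytopes

When the gains are integers, exactness has no additional cost.

**Corollary 4.7.** Consider a family of polytopes $\mathcal{P}\subset\mathbb{R}^n$ with integer vertices in $[-M,M]^n$, $M\ge1$. Suppose that a vertex maximizing a given integer objective can be found in time polynomial in $n$, $\log M$ and the bit length of the objective. Then a network of size $\operatorname{poly}(n,\log M)$ computes

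$$\theta\mapsto\max_{y\in\mathcal{P}}\theta^\top y$$

exactly for all $\theta\in\mathbb{R}^n$.

***Proof:*** The region of a vertex $y$ is defined by $(y-y')^\top\theta\ge0$ for all vertices $y'$, and its matrix is $y^\top$. Assumption 3.1 holds with $h=2M$ and the optimization algorithm as locator. Apply Theorem 3.7.*(ii)* with $D=1$. ■

By Edmonds' algorithm [20], the corollary covers maximum weight perfect matching. It also covers the assignment problem and weighted matroid intersection for explicitly represented matroids.

**Remark 4.8.** *Hertrich and Loho [11] show that a network of size $\mathsf{s}$ for this map yields polytopes $\mathcal{P}_1$ and $\mathcal{P}_2$, of extension complexity $O(\mathsf{s})$, with $\mathcal{P}+\mathcal{P}_1=\mathcal{P}_2$. The perfect matching polytope thus has polynomial virtual extension complexity, although its extension complexity is exponential [21].*

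## 5 Conclusions and future lines of work

An exponential number of regions does not prevent a compact explicit description of linear MPC. A network of polynomial size identifies the active set at every feasible state and evaluates the solution to any prescribed number of significant digits. The only obstacle to exact evaluation is the common denominator of the affine pieces, which determines the optimal size up to a polynomial.

Three questions remain open.

- Our lower bounds count the bits of rational constants. We do not know whether polynomially many instructions suffice for the exact law when arbitrary real constants are allowed.
- The construction is randomized, and we have no deterministic polynomial time version.
- The networks are large and are analysed in exact arithmetic. It remains to be seen whether the banded structure exploited in [1] leads to versions that are small and numerically robust enough for an embedded system.
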